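\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\setlist[enumerate]{label={(\roman*)}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
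\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\db}{\bar\partial}
\newcommand{\nb}{\bar\nabla}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[Bridgeland stability and moment maps]{A Hitchin--Kobayashi correspondence for Bridgeland stability on abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Hitchin--Kobayashi correspondence for Bridgeland stability. To each stability condition on an abelian surface of Picard rank at most three we attach a noncommutative K\"ahler torus. We show that a complex of coherent sheaves is polystable if and only if its Fourier--Mukai transform is, up to shift, a vector bundle on this torus admitting a Hermitian Yang--Mills metric. A single moment map therefore detects the stability of every object, with no large volume limit and no symmetry assumption.

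The analytic input is a Donaldson--Uhlenbeck--Yau theorem for noncommutative tori of complex dimension two whose deformation parameter is badly approximable. Such tori turn out to satisfy the Sobolev inequalities of a Riemann surface, and as a consequence their weakly holomorphic subbundles have no singularities.
\end{abstract}

\maketitle

\section{Introduction}

A holomorphic vector bundle on a compact K\"ahler manifold is slope polystable precisely when it carries a Hermitian Yang--Mills metric \cite{Do,UY}. The conceptual reason, due to Atiyah--Bott \cite{AB}, is that the Hermitian Yang--Mills operator is a moment map. Bridgeland's stability conditions \cite{Br2} extend the idea of slope stability to complexes of coherent sheaves, and a basic problem is to find a moment map standing in the same relation to them.

The best studied candidate is the deformed Hermitian Yang--Mills equation \cite{CY}, or more generally the $Z$-critical equation \cite{DMS}. Dervan--Hallam showed that this equation is canonically attached to a central charge as a moment map \cite{DH}. However, the two-form involved need not be positive, and the equation is defined only for vector bundles. In higher rank its link with stability has been established in the large volume limit when the graded object is locally free \cite{DMS}, in one direction for rank two bundles on surfaces \cite{KS}, and for certain bundles with symmetry \cite{CZ,LS}. Haiden--Katzarkov--Kontsevich--Pandit have proposed a general framework for such correspondences \cite{HKKP}.

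We solve the problem for abelian surfaces of Picard rank at most three, by keeping the Hermitian Yang--Mills equation and deforming the space on which it is posed. There are three parts to this.
\begin{enumerate}
\item We prove the Donaldson--Uhlenbeck--Yau theorem on a class of noncommutative tori of complex dimension two.
\item We show that each stability condition on such an abelian surface has a heart which is \emph{exactly} the category of holomorphic vector bundles on one of these tori. Torsion sheaves, ideal sheaves and complexes in this heart all become smooth bundles.
\item We deduce that Bridgeland polystability is equivalent to the solvability of an elliptic equation, which is the moment map equation for a positive definite K\"ahler form. The same equation serves for all numerical classes, and the stability condition may lie on walls.
\end{enumerate}

\subsection*{Main results for noncommutative tori}
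A lattice $\Gamma\subset\C^2$ and a real alternating form $\theta$ determine an algebra $A_\theta$, which deforms the algebra of smooth functions on the dual complex torus. A \emph{holomorphic bundle} is a finitely generated projective $A_\theta$-module with two commuting Cauchy--Riemann operators $D_1,D_2$. It has a rank and a degree, both real numbers, so slope stability makes sense. A Hermitian metric is \emph{Hermitian Yang--Mills} if its mean curvature
$$K=[D_1,D_1^*]+[D_2,D_2^*]$$
is a constant. We call $\theta$ \emph{badly approximable} if $|\gamma|\dist(\theta(\gamma,\cdot),\Gamma^*)$ is bounded away from zero for $0\neq\gamma\in\Gamma$.

\begin{theorem}\label{thmA}
Suppose $\theta$ is badly approximable. A holomorphic bundle over $A_\theta$ admits a Hermitian Yang--Mills metric if and only if it is polystable. The metric is unique up to holomorphic automorphisms.
\end{theorem}

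Yang--Mills theory on noncommutative tori goes back to Connes--Rieffel \cite{Co,CR}, and noncommutative instantons to Nekrasov--Schwarz \cite{NS,ANS}. Bhattacharya--Kontsevich interpret equations of this shape as infinite-dimensional versions of King's equation \cite{BK}. In complex dimension one the holomorphic theory is due to Polishchuk--Schwarz \cite{PS} and Polishchuk \cite{Po}, who identified holomorphic bundles with a heart in the derived category of an elliptic curve. We know of no earlier version of Theorem \ref{thmA} in dimension two.

We use the continuity method of Uhlenbeck--Yau. Its hardest step is the regularity of weakly holomorphic subbundles, whose classical proofs restrict to curves or take determinants. Neither operation is available here. What replaces them is the observation that noncommutativity halves the dimension: a trigonometric polynomial $a$ of degree $R$ satisfies $\|a\|_\infty\leq CR\|a\|_2$, whereas on an ordinary four-torus the sharp factor is $R^2$. The energy of a subbundle thereby becomes a critical quantity, and an argument of Wente type shows that weakly holomorphic subbundles are smooth.

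\subsection*{Main results for abelian surfaces}
Let $X=V/\Gamma$ be a complex abelian surface. Classes $B,\omega\in\NS(X)_\R$, with $\omega$ ample, determine a stability condition $\sigma=(Z,\cP)$ on $D^b(X)$ with central charge
$$Z(E)=-\int_Xe^{-B-i\omega}\ch(E).$$
Every numerical stability condition with the full support property is of this form, up to the action of $\widetilde{\mathrm{GL}}{}^+_2(\R)$ \cite{Br3,HMS}. This action does not change the polystable objects.

Suppose $X$ has Picard rank at most three, which excludes only countably many surfaces. We may then fix a class $\eta\in H^{1,1}(X,\R)$ which is orthogonal to $\NS(X)$ and satisfies $\eta^2=-\omega^2$. For $s\in\R$ set
\begin{equation}\label{eq:beta}
\beta=-B+\omega\sinh s+\eta\cosh s,\qquad \kappa=\omega\cosh s+\eta\sinh s,
\end{equation}
and define $\phi_0\in(0,1)$ by $\cot\pi\phi_0=\sinh s$. We identify cohomology classes with constant forms. The form $\kappa$ is K\"ahler, since $\kappa^2>0$ and $\kappa\cdot\omega>0$. We use it as the metric on $V$, and take $\theta=-\beta$. Call $s$ \emph{admissible} if $\beta$ is badly approximable and $Z$ takes no nonzero value on the line $\R e^{i\pi\phi_0}$.

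Although $\beta$ is not the class of a line bundle on $X$, it is the curvature of a line bundle $L_\beta$ on $V$. For $E\in D^b(X)$ let $\Phi(E)$ be the rapidly decreasing Dolbeault complex of $E\otimes L_\beta$ on $V$. The algebra $A_\theta$ acts on it by magnetic translations, and $D_j$ acts as multiplication by the coordinate $z_j$.

\begin{theorem}\label{thmB}
The admissible values of $s$ are dense in $\R$, and for each of them the following hold.
\begin{enumerate}
\item The functor $\Phi$ restricts to an equivalence between the heart $\cP((\phi_0,\phi_0+1])$ and the category of holomorphic bundles over $A_\theta$.
\item We have $Z(E)=-\rk\Phi(E)-\pi e^{i\pi\phi_0}\deg\Phi(E)$.
\item An object $E\in D^b(X)$ is $\sigma$-polystable if and only if, up to shift, $\Phi(E)$ is a holomorphic bundle admitting a Hermitian Yang--Mills metric.
\end{enumerate}
\end{theorem}

By (ii), the endomorphism $\tilde Z=-1-\pi e^{i\pi\phi_0}K$ has trace $Z(E)$. For an object of phase $\phi$ in the heart, the Hermitian Yang--Mills equation reads
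$$\Ima\big(e^{-i\pi\phi}\tilde Z\big)=0,$$
which is the shape of the equations considered in \cite{DMS,DH}.

The duality between gerby and noncommutative tori which underlies $\Phi$ is due to Block \cite{Bl}; we give a short proof of the version we need. On the algebraic side, Minamide--Yanagida--Yoshioka showed that for a fixed class, and a stability condition which is general for that class, stable objects become stable twisted sheaves on a Fourier--Mukai partner \cite{MYY}. There the partner depends on the class. Here the transcendental class $\eta$ allows one noncommutative partner to reproduce the entire central charge. A correspondence of Donaldson--Uhlenbeck--Yau type in derived categories is also the subject of the recent preprint \cite{Pre}. Our argument does not use it, and we have not compared the two formulations.

\subsection*{Outlook}
Seiberg--Witten argued on physical grounds that noncommutative instantons and deformed instantons describe the same branes \cite{SW}. This motivates our choice of equation, but we prove nothing about the deformed Hermitian Yang--Mills equation on $X$ itself. We also leave open the case of Picard rank four, where $\eta$ does not exist, and the extension of Theorem \ref{thmA} to all $\theta$.

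\subsection*{Outline}
Section \ref{sec2} introduces the equation and its moment map property. Section \ref{sec3} contains the Sobolev inequalities and the regularity theorem. We prove Theorem \ref{thmA} in Section \ref{sec4}, and Theorem \ref{thmB} in Section \ref{sec5}.

\section{Geometric PDEs on noncommutative tori}\label{sec2}

\subsection{Noncommutative tori}
Let $V$ be a complex vector space of dimension two with a flat K\"ahler form $\kappa=\frac i2\sum dz_j\wedge d\bar z_j$. Fix a lattice $\Gamma\subset V$, with dual $\Gamma^*=\Hom(\Gamma,\ZZ)$, and a real alternating form $\theta$ on $V$.

\begin{definition}
The \emph{noncommutative torus} $A=A_\theta$ is the $*$-algebra of series $a=\sum_{\gamma\in\Gamma}a_\gamma U_\gamma$ with rapidly decreasing complex coefficients, where
$$U_\gamma U_\delta=e^{\pi i\theta(\gamma,\delta)}U_{\gamma+\delta},\qquad U_\gamma^*=U_{-\gamma}.$$
\end{definition}

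The role of the integral is played by the trace $\tau(a)=a_0$. The complex structure is given by the commuting derivations
$$\db_jU_\gamma=z_j(\gamma)U_\gamma,\qquad \partial_jU_\gamma=-\overline{z_j(\gamma)}U_\gamma.$$
Thus $(\db_ja)^*=\partial_ja^*$, and the Laplacian $\Delta=-\sum\partial_j\db_j$ multiplies $U_\gamma$ by $|\gamma|^2$.

We extend this notation to the matrix algebras $M_N(A)$, which are closed under holomorphic functional calculus \cite{Co}. The norms $\|a\|_q=\tau(|a|^q)^{1/q}$ satisfy H\"older's inequality. We write $\|a\|_\infty$ for the operator norm on $L^2$, and $L^\infty$ for the associated von Neumann algebra. The Sobolev space $H^t$ has squared norm $\sum(1+|\gamma|^2)^t|a_\gamma|^2$, so $A=\bigcap_tH^t$. Rellich's lemma and linear elliptic theory for operators with leading term $\Delta$ follow from Fourier series, as on an ordinary torus. The Leibniz rule holds on $H^1\cap L^\infty$, as one sees using difference quotients.

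\begin{definition}
The form $\theta$ is \emph{badly approximable} if there is a $c>0$ such that
$$|\gamma|\,|\theta(\gamma,\cdot)-m|\geq c\qquad\text{for all }0\neq\gamma\in\Gamma\text{ and }m\in\Gamma^*.$$
\end{definition}

For example, a unimodular integral form multiplied by a real quadratic irrational is badly approximable.

\subsection{Hermitian Yang--Mills metrics}

\begin{definition}
A \emph{holomorphic bundle} is a finitely generated projective right $A$-module $\E$, together with commuting $\C$-linear maps $D_1,D_2:\E\to\E$ satisfying
\begin{equation}\label{eq:leibniz}
D_j(ea)=(D_je)a+e\,\db_ja.
\end{equation}
A \emph{morphism} is an $A$-linear map commuting with the $D_j$. A \emph{subbundle} is a submodule which is preserved by the $D_j$ and is a direct summand as an $A$-module.
\end{definition}

These notions do not depend on $\kappa$, as the $D_j$ transform linearly with the coordinates. A \emph{Hermitian metric} is an $A$-valued inner product $H$ making $\E$ isometric to $pA^N$ for a projection $p\in M_N(A)$; projections are always self-adjoint. The algebra $\B=\End_A\E=pM_N(A)p$ inherits the trace and the norms above. We write $D_j^*$ for the formal adjoint with respect to the scalar product $\tau\circ H$, and for $b\in\B$ we set
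$$\nb_jb=[D_j,b],\qquad \nabla_jb=-[D_j^*,b]=(\nb_jb^*)^*.$$
Write $D_j=p\db_j+a_j$ with $a_j\in\B$, and put $\alpha_j=a_j+[p,\db_jp]$. Then on $\B$ we have
\begin{equation}\label{eq:alpha}
\nb_j=\db_j+[\alpha_j,\cdot\,],\qquad\nabla_j=\partial_j-[\alpha_j^*,\cdot\,].
\end{equation}
In particular $\tau(\nb_jb)=\tau(\nabla_jb)=0$, and $\|\nb b\|_2+\|b\|_2$ is equivalent to the $H^1$-norm.

The \emph{curvature} has components $F_{j\bar k}=[D_k,D_j^*]\in\B$, and the \emph{mean curvature} is $K=\sum_jF_{j\bar j}$. We define
$$\rk\E=\tau(\mathrm{Id}_\E),\qquad\deg\E=\tau(K),\qquad\mu(\E)=\deg\E/\rk\E.$$
Nonzero bundles have positive rank. Any other metric has the form $H(\cdot,h\,\cdot)$ for a positive invertible $h\in\B$, and we denote its curvature and mean curvature by $F^h$ and $K_h$. The Chern--Weil identities take their usual form.

\begin{lemma}\label{lem:cw}
The following hold.
\begin{enumerate}
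\item We have $F^h_{j\bar k}=F_{j\bar k}-\nb_k(h^{-1}\nabla_jh)$.
\item The rank and degree are given by homomorphisms $K_0(A)\to\R$.
\item A projection $\Pi\in\B$ defines a subbundle if and only if $(1-\Pi)\nb_j\Pi=0$ for $j=1,2$. In that case $\deg(\Pi\E)=\tau(K\Pi)-\|\nb\Pi\|_2^2$.
\item The number $\sum_{j,k}\tau(F^h_{j\bar k}F^h_{k\bar j})-\tau(K_h^2)$ is independent of $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
The new adjoint of $D_j$ is $h^{-1}D_j^*h=D_j^*-h^{-1}\nabla_jh$, which gives (i). Replacing $D_j$ by $D_j+a_j$ changes $K$ by $\sum(\nb_ja_j^*+\nabla_ja_j+[a_j,a_j^*])$, which has trace zero. Neither calculation needs the $D_j$ to commute, so $\tau(K)$ is an additive invariant of finitely generated projective modules. This proves (ii).

For (iii), note that $(1-\Pi)\nb_j\Pi=(1-\Pi)D_j\Pi$. When this vanishes, $D_j$ is upper triangular, with first row $(D_j',b_j)$ say. Then $\Pi K\Pi=\sum([D_j',D_j'^*]+b_jb_j^*)$ and $\nb_j\Pi=-b_j$, and we take traces.

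For (iv), put $a_j=h^{-1}\nabla_jh$, expand using (i) and integrate by parts. The terms linear in $a$ cancel by the Bianchi identity $\nb_jF_{j\bar k}=\nb_kF_{j\bar j}$. The quadratic terms cancel because $\nb_1$ and $\nb_2$ commute.
\end{proof}

\begin{definition}
A metric is \emph{Hermitian Yang--Mills} if $K=\mu(\E)$. A nonzero bundle is \emph{stable} if all its proper nonzero subbundles have smaller slope. It is \emph{polystable} if it is a finite direct sum of stable bundles of equal slope.
\end{definition}

\subsection{The Hermitian Yang--Mills condition as a moment map}
Fix the Hermitian module $\E$. The pairs $(D_1,D_2)$ satisfying \eqref{eq:leibniz} form an affine space modelled on $\B\oplus\B$, with the flat K\"ahler metric $\sum\|a_j\|_2^2$. The unitary group of $\B$ acts by conjugation, preserving the locus $[D_1,D_2]=0$. For self-adjoint $u\in\B$, the derivative of $\tau(uK)$ in the direction $(a_1,a_2)$ is
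$$2\Rea\sum_j\tau\big([u,D_j]a_j^*\big).$$
Since $iu$ generates the vector field $(i[u,D_j])_j$, this says that $K-\mu(\E)$ is a moment map, up to a constant factor.

\section{Regularity on noncommutative tori}\label{sec3}

Throughout Sections \ref{sec3} and \ref{sec4} we assume that $\theta$ is badly approximable. The letter $C$ denotes constants which depend only on the torus and on fixed background data.

\subsection{Sobolev inequalities}
The following estimate is the only place where the Diophantine hypothesis is used. Its proof adapts an argument which bounds expectation values of anticommuting observables by a Lov\'asz number; see for example \cite{HO}.

\begin{proposition}\label{prop:bernstein}
Let $R\geq1$, and suppose $a\in M_N(A)$ satisfies $a_\gamma=0$ for $|\gamma|>R$. Then $\|a\|_\infty\leq CR\|a\|_2$.
\end{proposition}

\begin{proof}
Working entry by entry, we may assume $N=1$. All indices below range over $\{\gamma\in\Gamma:|\gamma|\leq R\}$. By hypothesis the points $\theta(\gamma,\cdot)$ of the four-torus $\Gamma^*_\R/\Gamma^*$ are $(c/2R)$-separated. The large sieve inequality states that for such points $y_\gamma$, and for a trigonometric polynomial $f$ with frequencies of length at most $R$, one has $\sum|f(y_\gamma)|^2\leq CR^4\|f\|_2^2$. Hence the matrix $T=(e^{-2\pi i\theta(\gamma,\delta)})_{\gamma,\delta}$ has operator norm at most $CR^2$.

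Let $\xi\in L^2$ be a unit vector, and set
$$c_\gamma=\langle U_\gamma\xi,\xi\rangle,\qquad x_\gamma=\bar c_\gamma U_\gamma,\qquad S=\sum|c_\gamma|^2=\Big\langle\sum x_\gamma\xi,\xi\Big\rangle.$$
The commutation relations give $x_\gamma^*x_\delta=T_{\gamma\delta}\,x_\delta x_\gamma^*$. Therefore
$$S^2\leq\Big\|\sum x_\gamma\xi\Big\|^2=\sum_{\gamma,\delta}T_{\gamma\delta}\langle x_\gamma^*\xi,x_\delta^*\xi\rangle\leq\|T\|\,S,$$
because the Gram matrix $\langle x_\gamma^*\xi,x_\delta^*\xi\rangle$ is positive semidefinite with trace $S$. So $S\leq CR^2$, and $|\langle a\xi,\xi\rangle|\leq S^{1/2}\|a\|_2\leq CR\|a\|_2$. The norm of an operator is at most twice its numerical radius, which finishes the proof.
\end{proof}

Write $a=\sum_{k\geq0}a_k$, where $a_0$ contains the frequencies $|\gamma|\leq1$ and $a_k$ those with $2^{k-1}<|\gamma|\leq2^k$. We say that $a_k$ has \emph{level} $k$.

\begin{corollary}\label{cor:sobolev}
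For $2\leq q\leq\infty$ and $t>1-2/q$, the space $H^t$ embeds continuously in $L^q$. For $t>1$ it is a Banach algebra.
\end{corollary}

\begin{proof}
Interpolation gives $\|a_k\|_q\leq C2^{k(1-2/q)}\|a_k\|_2$, and summing proves the first claim. For the second, the product $a_{\leq k-2}b_{\leq k-2}$ has no component of level $k$. Hence
$$\|(ab)_k\|_2\leq C\|a\|_{H^t}\|b_{\geq k-1}\|_2+C\|a_{\geq k-1}\|_2\|b\|_{H^t}.$$
We multiply by $2^{tk}$ and take $\ell^2$-norms.
\end{proof}

\subsection{Weakly holomorphic subbundles}
Fix a holomorphic bundle $\E=pA^N$ with a metric. A \emph{weakly holomorphic projection} is a projection $\Pi\leq p$ in $L^\infty\cap H^1$ satisfying $(1-\Pi)\nb_j\Pi=0$ for $j=1,2$. On an ordinary surface such projections can have point singularities.

\begin{theorem}\label{thm:regularity}
Every weakly holomorphic projection lies in $\B$, and so defines a subbundle. A sequence of weakly holomorphic projections which converges in $H^1$ converges in every $H^t$.
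\end{theorem}

\begin{proof}
We first derive a second-order equation. We have $\nb_j\Pi=\Pi\nb_j\Pi$. Differentiating $\Pi^2=\Pi$ then gives $(\nb_j\Pi)\Pi=0$, whose adjoint is $\Pi\nabla_j\Pi=0$. By \eqref{eq:alpha}, these identities become
$$\db_j\Pi=\Pi\db_j\Pi+f_j,\qquad\Pi\partial_j\Pi=g_j,$$
where $f_j=\Pi[\alpha_j,\Pi]-[\alpha_j,\Pi]$ and $g_j=\Pi[\alpha_j^*,\Pi]$. Apply $\partial_j$ to the first and $\db_j$ to the second. In the sense of distributions we obtain
\begin{equation}\label{eq:H-system}
-\Delta\Pi=J(\Pi,\Pi)+w,
\end{equation}
where
$$J(a,b)=\sum_j(\partial_ja\,\db_jb-\db_ja\,\partial_jb),\qquad w=\sum_j(\partial_jf_j+\db_jg_j)\in L^2.$$

The term $J$ has the Jacobian structure exploited by Wente \cite{We}: integration by parts shows that $\tau(J(a,b)c)$ is invariant under cyclic permutations of $a,b,c$. Suppose that $a,b,c$ have levels $i\leq j\leq k$, in some order. The trace vanishes unless $k\leq j+1$. By cyclic invariance we may leave the factor of level $k$ undifferentiated. We estimate the factor of level $i$ in $L^\infty$ by Proposition \ref{prop:bernstein} and the other two in $L^2$, obtaining
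\begin{equation}\label{eq:trilinear}
|\tau(J(a,b)c)|\leq C\,2^{i-k}\,2^{i+j+k}\|a\|_2\|b\|_2\|c\|_2.
\end{equation}

Set $e_k=2^k\|\Pi_k\|_2$, which is a square-summable sequence, and put
$$m_k=\sup_{j\geq k}e_j,\qquad\zeta_k=\sum_i2^{-|i-k|}e_i.$$
Then $\zeta_k\to0$. Pair \eqref{eq:H-system} with $\Pi_k$ for $k\geq1$. The left side has absolute value at least $e_k^2/4$. On the right, expand $J(\Pi,\Pi)$ into terms whose arguments have levels $i\leq j$. For each $i$ at most three values of $j$ contribute, and these satisfy $j\geq k-1$. By \eqref{eq:trilinear}, each contribution is at most $C2^{-|i-k|}e_ie_je_k$. Thus
\begin{equation}\label{eq:recursion}
e_k\leq C\zeta_km_{k-1}+C2^{-k}\|w_k\|_2.
\end{equation}

Suppose $w\in H^t$ for some $t\geq0$. Choose $k_0$ such that $C\zeta_k\leq2^{-t-2}$ for all $k\geq k_0$. For these $k$, inequality \eqref{eq:recursion} gives
$$m_k\leq2^{-t-2}m_{k-1}+C_t2^{-(t+1)k}\|w\|_{H^t}.$$
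Hence $m_k=O(2^{-(t+1)k})$, and so $\Pi\in H^{t+3/2}$. This space is an algebra by Corollary \ref{cor:sobolev}, so it contains $f_j$ and $g_j$. It follows that $w\in H^{t+1/2}$. Starting from $t=0$ and iterating shows that $\Pi$ is smooth.

Along a sequence which converges in $H^1$, the convergence $\zeta_k\to0$ is uniform. All the bounds above are then uniform, and the last claim follows by interpolation.
\end{proof}

\subsection{Kernels and cokernels}
A holomorphic map can still drop rank along a divisor. The hypothesis of the next result says that there are no divisors.

\begin{proposition}\label{prop:abelian}
Suppose that holomorphic bundles of equal rank have equal degree. Then the kernel and image of every morphism $f:\E\to\F$ are subbundles.
\end{proposition}

\begin{proof}
Choose metrics, and let $\Pi^{(n)}$ be the orthogonal projection of $\E\oplus\F$ onto the graph of $nf$. The graph is a subbundle isomorphic to $\E$, so Lemma \ref{lem:cw} gives
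\begin{equation}\label{eq:graph}
\|\nb\Pi^{(n)}\|_2^2=\tau(K\Pi^{(n)})-\deg\E.
\end{equation}
By the spectral theorem, $\Pi^{(n)}$ converges strongly, and hence in $L^2$, to the projection $\Pi$ onto the sum of the $L^2$-kernel of $f$ and the closure of its range. The sequence is bounded in $H^1$ by \eqref{eq:graph}, so $\Pi$ is weakly holomorphic.

By Theorem \ref{thm:regularity}, $\Pi$ defines a subbundle. Its rank is $\lim\tau(\Pi^{(n)})=\rk\E$, so its degree is $\deg\E$. Thus \eqref{eq:graph} also holds for $\Pi$, and $\|\nb\Pi^{(n)}\|_2\to\|\nb\Pi\|_2$. The convergence is therefore strong in $H^1$. By Theorem \ref{thm:regularity} again, it holds in operator norm.

The upper left entry of $\Pi^{(n)}$ is $(1+n^2f^*f)^{-1}$. Its norm convergence means that the spectrum of $f^*f$ misses an interval $(0,\delta)$. Holomorphic functional calculus then provides an $A$-linear map $g:\F\to\E$ with $fgf=f$. Hence the kernel and image of $f$ are direct summands.
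\end{proof}

\section{Stable bundles as zeroes of the moment map}\label{sec4}

We now prove Theorem \ref{thmA}, following the strategy of Uhlenbeck--Yau \cite{UY}. Pointwise arguments are not available, and we replace them by one trace identity.

Let $h\in\B$ be positive and invertible. Left and right multiplication by $h$ are commuting self-adjoint operators on $L^2$, with spectral variables $x$ and $y$ respectively. Let $\nu$ be the sum of the joint spectral measures of the vectors $\nabla_1h$ and $\nabla_2h$. If $\psi$ is a real rational function with no poles on $(0,\infty)$, then $\nabla_j\psi(h)$ is obtained from $\nabla_jh$ by applying the multiplier $(\psi(x)-\psi(y))/(x-y)$. Lemma \ref{lem:cw} and integration by parts therefore give
\begin{equation}\label{eq:key}
\tau\big((K_h-K)\psi(h)\big)=\int\frac{\psi(x)-\psi(y)}{x(x-y)}\,d\nu(x,y).
\end{equation}

\subsection{The continuity method}
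Write $\mu=\mu(\E)$. For $0<\epsilon\leq1$ we consider the equation
\begin{equation}\label{eq:path}
K_h-\mu+\epsilon(h-h^{-1})=0.
\end{equation}
After multiplying by $h$, it reads
\begin{equation}\label{eq:expanded}
\sum_j\nb_j\nabla_jh=\sum_j(\nb_jh)h^{-1}(\nabla_jh)+h(K-\mu)+\epsilon(h^2-1).
\end{equation}
We choose the background metric so that a solution exists for $\epsilon=1$. To do so, take any metric $H'$, with mean curvature $K'$. Let $h$ be the positive solution of $h-h^{-1}=\mu-K'$, and use $H=H'(\cdot,h^{-1}\cdot)$ as the background.

\begin{lemma}\label{lem:c0}
Solutions of \eqref{eq:path} satisfy
$$\epsilon\|h-h^{-1}\|_\infty\leq\|K-\mu\|_\infty,\qquad\|h^{\pm1}\|_\infty\leq C\|h^{\pm1}\|_2,$$
with $C$ independent of $\epsilon$.
\end{lemma}

\begin{proof}
Taking $\psi(x)=x^m$ in \eqref{eq:key} gives $\epsilon\,\tau((h-h^{-1})h^m)\leq\|K-\mu\|_\infty\tau(h^m)$. Letting $m\to\infty$ bounds $\epsilon(x-x^{-1})$ at the top of the spectrum of $h$. The choice $\psi(x)=-x^{-m}$ treats the bottom of the spectrum. This proves the first inequality, and shows that $K_h$ is uniformly bounded.

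For a nonzero integer $n$ and $x,y>0$ we have $x|x^n-y^n|\leq|n|\,|x-y|\,(x^n+y^n)$. So \eqref{eq:key} with $\psi(x)=x^{2n}$ gives
\begin{equation}\label{eq:moser}
\|\nabla h^n\|_2^2=\int\Big(\frac{x^n-y^n}{x-y}\Big)^2d\nu\leq|n|\,\big|\tau((K_h-K)h^{2n})\big|\leq C|n|\,\tau(h^{2n}).
\end{equation}
Since $H^1\subset L^4$, we obtain $\|h^{\pm1}\|_{4n}\leq(Cn)^{1/2n}\|h^{\pm1}\|_{2n}$ for $n\geq1$. Iterating over $n=1,2,4,\ldots$ proves the second inequality.
\end{proof}

\begin{lemma}\label{lem:higher}
A bound on $\|h\|_\infty+\|h^{-1}\|_\infty$ for solutions of \eqref{eq:path} implies a bound in every $H^t$, independent of $\epsilon$.
\end{lemma}

\begin{proof}
By \eqref{eq:moser}, the elements $a_j=h^{-1}\nabla_jh$ are bounded in $L^2$. The adjoint of $F^h_{j\bar k}$ for the new metric is $F^h_{k\bar j}$, and the two metrics are uniformly equivalent. So Lemma \ref{lem:cw} (iv) bounds $F^h$ in $L^2$. By part (i) of the same lemma, the $a_j$ are bounded in $H^1$, and hence in $L^6$. Differentiating $\nabla_jh=ha_j$ shows that $h$ is bounded in $H^2$, and the same then holds for $h^{-1}$.

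Let $d$ stand for the derivations $\partial_j,\db_j$. Differentiating \eqref{eq:expanded} and applying Corollary \ref{cor:sobolev} gives
$$\|h\|_{H^3}\leq C\big(1+\|d^2h\|_4(1+\|dh\|_4)+\|dh\|_6^3\big)\leq C\big(1+\|h\|_{H^{11/4}}\big).$$
By interpolation, $h$ is bounded in $H^3$. Finally, suppose that $h$ is bounded in $H^k$ and $h^{-1}$ in $H^{k-1}$, where $k\geq3$. As $H^{k-1}$ is an algebra, \eqref{eq:expanded} bounds $h$ in $H^{k+1}$, while $dh^{-1}=-h^{-1}(dh)h^{-1}$ bounds $h^{-1}$ in $H^k$. We conclude by induction.
\end{proof}

\begin{proposition}\label{prop:path}
Equation \eqref{eq:path} has a solution for every $\epsilon\in(0,1]$.
\end{proposition}

\begin{proof}
The set of such $\epsilon$ contains $1$, and it is closed in $(0,1]$ by Lemmas \ref{lem:c0} and \ref{lem:higher}. To prove openness, consider the map sending $h$ to $h$ times the left side of \eqref{eq:path}. Near a solution, this is a smooth map from self-adjoint elements of $H^4$ to self-adjoint elements of $H^2$. Its derivative at the solution, in the direction $hu$, is $hLu$, where
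$$Lu=-\sum_j\nb_j\nabla^h_ju+\epsilon(hu+uh^{-1}).$$
Here $\nabla^h$ is defined using the new metric, whose adjoint we denote by $\dagger$. For $u\neq0$ we have
$$\tau(u^\dagger Lu)=\sum_j\tau\big((\nabla_j^hu)^\dagger\nabla_j^hu\big)+\epsilon\,\tau(u^\dagger hu)+\epsilon\,\tau(uh^{-1}u^\dagger)>0.$$
So $L$ is injective. It is elliptic of index zero, and hence invertible. The implicit function theorem gives solutions for nearby $\epsilon$, and these are smooth by the induction at the end of the previous proof.
\end{proof}

\subsection{The destabilising subbundle}

\begin{proposition}\label{prop:destab}
Suppose that a sequence of solutions $h_i$ of \eqref{eq:path}, with parameters $\epsilon_i$, satisfies $\|h_i\|_\infty\|h_i^{-1}\|_\infty\to\infty$. Then $\E$ is not stable.
\end{proposition}

\begin{proof}
Set $k_i=h_i/\|h_i\|_\infty$. By \eqref{eq:moser} these are bounded in $H^1$. After passing to a subsequence, they converge in $L^2$ to some $k$ with $0\leq k\leq1$. Let $\Pi$ be the projection onto the kernel of $k$.

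We first show that $\Pi$ is nontrivial. Lemma \ref{lem:c0} gives $\|k\|_2\geq1/C$, so $\Pi\neq1$. Put $M_i=\|k_i^{-1}\|_\infty$, which tends to infinity. The inequality $M_i\leq C\|k_i^{-1}\|_2$ implies that, for some fixed $c>0$, the spectral projection of $k_i^{-1}$ for the interval $[cM_i,M_i]$ has trace at least $c$. Hence $\tau(\delta(k+\delta)^{-1})\geq c$ for every $\delta>0$, and so $\Pi\neq0$.

Choose $\delta_i\to0$ so slowly that $r_i=\delta_i(k_i+\delta_i)^{-1}$ converges to $\Pi$ in $L^2$. Define $Y_{j,i}$ by
\begin{equation}\label{eq:Y}
\nabla_jr_i=(1-r_i)^{1/2}\,Y_{j,i}\,r_i^{1/2}.
\end{equation}
We apply \eqref{eq:key} to $k_i$, with $\psi(x)=x/(x+\delta_i)$. Since $K_{k_i}=K_{h_i}$, this gives
$$\sum_j\|Y_{j,i}\|_2^2=\int\frac{\delta_i\,d\nu}{x(x+\delta_i)(y+\delta_i)}=\tau\big((K_{h_i}-K)(1-r_i)\big).$$
By \eqref{eq:path}, $K_{h_i}-\mu$ is a decreasing function of $h_i$, and it has trace zero. On the other hand $1-r_i$ is an increasing function of $h_i$. Chebyshev's integral inequality therefore gives $\tau((K_{h_i}-\mu)(1-r_i))\leq0$. As $\tau(K-\mu)=0$, we conclude that
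\begin{equation}\label{eq:Ybound}
\sum_j\|Y_{j,i}\|_2^2\leq\tau((K-\mu)r_i).
\end{equation}

We may thus assume that $Y_{j,i}$ converges weakly in $L^2$ to some $Y_j$. The two outer factors in \eqref{eq:Y} converge strongly to $1-\Pi$ and $\Pi$. Hence $\Pi\in H^1$ and $\nabla_j\Pi=(1-\Pi)Y_j\Pi$. Taking adjoints shows that $\Pi$ is weakly holomorphic, so it defines a subbundle by Theorem \ref{thm:regularity}. By \eqref{eq:Ybound} we have $\|\nb\Pi\|_2^2\leq\tau((K-\mu)\Pi)$. By Lemma \ref{lem:cw}, this says that $\mu(\Pi\E)\geq\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Suppose $\E$ is stable, and take solutions of \eqref{eq:path} with $\epsilon\to0$. Proposition \ref{prop:destab} bounds $\|h\|_\infty\|h^{-1}\|_\infty$. The trace of \eqref{eq:path} gives $\tau(h-h^{-1})=0$, so both factors are at least one, and hence both are bounded. By Lemma \ref{lem:higher}, a subsequence converges smoothly to a Hermitian Yang--Mills metric. For a polystable bundle we take direct sums.

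Conversely, suppose $K=\mu$. By Lemma \ref{lem:cw}, every subbundle has slope at most $\mu$, with equality only if $\nb\Pi=0$. In that case $\E$ splits as a sum of two Hermitian Yang--Mills bundles. The space of holomorphic endomorphisms is finite-dimensional by Rellich's lemma, so after finitely many splittings all the summands are stable.

Finally, if $K_h=K$, then \eqref{eq:key} with $\psi(x)=x$ gives $\nabla h=0$, and hence $\nb h=0$. So $h^{1/2}$ is a holomorphic automorphism relating the two metrics.
\end{proof}

\section{Bridgeland stable objects as zeroes of the moment map}\label{sec5}

\subsection{The Fourier--Mukai transform}
In this subsection $X=V/\Gamma$ is any abelian surface, $\kappa$ is any flat K\"ahler form, $\beta$ is any constant real $(1,1)$-form, and $\theta=-\beta$. We identify algebraic and analytic coherent sheaves on $X$.

Let $\D$ be the ring obtained by adjoining two commuting variables $D_1,D_2$ to $A$, in such a way that a right $\D$-module is an $A$-module with commuting operators satisfying \eqref{eq:leibniz}. Let $\T$ be the thick subcategory generated by the holomorphic bundles in the derived category of $\D$-modules.

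\begin{lemma}\label{lem:serre}
For holomorphic bundles $\E$ and $\F$, the groups $\Ext^*_\D(\E,\F)$ are computed by the Dolbeault complex
$$\Big(\Hom_A(\E,\F)\otimes\Lambda^\bullet\langle\zeta_1,\zeta_2\rangle,\ \sum_j[D_j,\cdot\,]\,\zeta_j\Big),$$
compatibly with composition. For $M,N\in\T$, the space $\Ext^*(M,N)$ is finite-dimensional and $\Ext^i(M,N)$ is dual to $\Ext^{2-i}(N,M)$.
\end{lemma}

\begin{proof}
The ring $\D$ is free over $A$ on the monomials in $D_1,D_2$. Consider the Koszul complex of the two endomorphisms $e\otimes u\mapsto D_je\otimes u-e\otimes D_ju$ of $\E\otimes_A\D$. Filtering by degree shows that it is a projective resolution of $\E$. The Dolbeault complexes act on these resolutions, with the $\zeta_j$ acting by contraction. This proves the first claim. It also identifies $\T$ with the idempotent completion of the category of twisted complexes over the Dolbeault dg category.

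The Dolbeault Laplacian has leading term $\Delta$, so Hodge theory applies and the cohomology is finite-dimensional. The functional taking $\tau$ of the coefficient of $\zeta_1\zeta_2$ is a graded trace which vanishes on boundaries. The pairing it defines on cohomology is perfect, since the conjugate-linear Hodge star preserves harmonic forms. The trace extends to twisted complexes, and perfectness passes to cones by the five lemma and to direct summands.
\end{proof}

Write $\beta=\frac i2\sum\beta_{jk}dz_j\wedge d\bar z_k$, and put $\beta\langle z,w\rangle=\sum\beta_{jk}z_j\bar w_k$. Let $L_\beta$ be the trivial line bundle on $V$ with the metric $e^{-\pi\beta\langle z,z\rangle}$, whose first Chern form is $\beta$. The \emph{magnetic translations}
$$(fU_\gamma)(z)=e^{\pi\beta\langle z,\gamma\rangle-\frac\pi2\beta\langle\gamma,\gamma\rangle}f(z-\gamma)$$
are holomorphic isometries of $L_\beta$, and they satisfy the relations of $A_\theta$.

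For $U\subset X$ open, let $\cL(U)$ consist of the holomorphic sections of $L_\beta$ over the preimage of $U$ whose norms decay faster than any power of $|z|$, locally uniformly over $U$. Letting $D_j$ act as multiplication by $z_j$ makes $\cL$ a sheaf of $(\cO_X,\D)$-bimodules. Over a small ball in $X$, lifted to $V$, it is the sheaf of holomorphic functions with values in the Fr\'echet space $A$, and $D_j=z_j+\db_j$. We define
$$\Phi(E)=R\Gamma\big(X,E\otimes^L_{\cO_X}\cL\big).$$
The following is a form of Block's duality \cite{Bl}.

\begin{proposition}\label{prop:FM}
The functor $\Phi$ is an equivalence $D^b(X)\to\T$, and
\begin{equation}\label{eq:RR}
\rk\Phi(E)=\int_Xe^\beta\ch(E),\qquad\deg\Phi(E)=-\frac1\pi\int_X\kappa\,e^\beta\ch(E).
\end{equation}
The transform of a skyscraper sheaf $\cO_x$ is $A$, with $D_j=\db_j+x_j$.
\end{proposition}

\begin{proof}
\emph{Points.} Lift $x$ to $V$. The functions $z_j-x_j$ form a regular sequence on the stalk $\cL_x$, with quotient $A$. So for a sheaf $G$ of finite length supported at $x$, we have $\Phi(G)=G\otimes_\C A$ with $D_j=z_j\otimes1+1\otimes\db_j$. In particular $\Phi(\cO_x)$ is as claimed. It has rank one and $K=0$, in agreement with \eqref{eq:RR}.

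\emph{Positive line bundles.} Let $M$ be a line bundle for which $b=c_1(M)+\beta$ is positive, and give $M$ a metric of constant curvature. The Dolbeault lemma holds for Fr\'echet-valued functions, so $\Phi(M)$ is the complex of Schwartz $(0,\bullet)$-forms on $V$ with values in $M\otimes L_\beta\cong L_b$. In unitary coordinates diagonalising $b$, with eigenvalues $b_1,b_2$, this is the Koszul complex of two annihilation operators. Expanding in Hermite functions shows that it resolves the space of rapidly decreasing holomorphic sections.

The Bargmann transform identifies this space with the Schwartz space of $\R^2$. Up to scalar factors, $\Gamma$ acts on it by translations and modulations along a lattice of covolume $\int_Xb^2/2$. By Rieffel \cite[Sections 2--3]{Ri}, this is a finitely generated projective module whose rank is that covolume, and the $L^2$-product comes from a Hermitian metric. On Fock space $[D_j,D_j^*]=-1/\pi b_j$. The degree is therefore
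$$-\frac1\pi\Big(\frac1{b_1}+\frac1{b_2}\Big)\int_X\frac{b^2}2=-\frac1\pi\int_X\kappa\wedge b,$$
again in agreement with \eqref{eq:RR}.

These line bundles classically generate $D^b(X)$ \cite{Or}, so $\Phi$ takes values in $\T$. Objects of $\T$ are perfect over $A$, so they have a rank and a degree by Lemma \ref{lem:cw}. The group $K_0(X)$ is generated by points and line bundles. The relation $(1-[L])^3=0$ expresses any line bundle in terms of those just considered. This proves \eqref{eq:RR}.

\emph{Full faithfulness.} Cohomological functors of finite type on $D^b(X)$ are representable \cite[Theorem 1.1]{BV}, so by Lemma \ref{lem:serre} the functor $\Phi$ has both adjoints. By \cite[Theorem 2.3]{Br1}, it is then enough to show that $\Phi$ is bijective on the groups $\Ext^*(\cO_x,\cO_y)$.

The Dolbeault complex computing $\Ext^*(\Phi\cO_x,\Phi\cO_y)$ is the Koszul complex of the operators $U_\gamma\mapsto z_j(\gamma+y-x)U_\gamma$ on $A$. It is acyclic when $x\neq y$ in $X$. When $x=y$ its cohomology is the exterior algebra on $\zeta_1,\zeta_2$. By the description of $\Phi(G)$ above, the self-extension of $\cO_x$ in the tangent direction $(t_1,t_2)$ is sent to $\pm\sum t_j\zeta_j$. So $\Phi$ induces a homomorphism of exterior algebras which is bijective in degree one, and hence in all degrees.

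\emph{Essential surjectivity.} Let $\E$ be a holomorphic bundle. The right adjoint gives a triangle $\Phi(E)\to\E\to N$ with $\Ext^*(\Phi(\cdot),N)=0$. The triangle splits by the duality in Lemma \ref{lem:serre}. Hence $N$ is a direct summand of $\E$, and so is a holomorphic bundle. We show that $N=0$ by a Liouville argument. This suffices, since the image of $\Phi$ is thick.

For each $x\in V$, the differential $d_x=\sum(D_j-x_j)\zeta_j$ on $N\otimes\Lambda^\bullet$ computes $\Ext^*(\Phi\cO_x,N)$, so it is exact. Hodge theory gives contracting homotopies
$$G_x=d_x^*(d_xd_x^*+d_x^*d_x)^{-1}$$
which depend smoothly on $x$. The unitary $U_\gamma$ conjugates $d_x$ to $d_{x+\gamma}$, so $G_x$ and its first derivatives are uniformly bounded on $L^2$.

Fix $\xi\in N$, and set $a=G_x(\xi\zeta_1\zeta_2)$ and $b_k=G_x(\partial a/\partial\bar x_k)$. Since $d_x$ is holomorphic in $x$, we have $d_xa=\xi\zeta_1\zeta_2$ and $d_xb_k=\partial a/\partial\bar x_k$. As $d_x$ is injective in degree zero, the bounded $L^2$-valued form $\sum b_kd\bar x_k$ on $V$ is $\db$-closed. Apply H\"ormander's estimate \cite[Theorem 4.4.2]{Ho} to its components in an orthonormal basis. This gives $u$ with $\partial u/\partial\bar x_k=b_k$ and $\int_V\|u\|_2^2(1+|x|^2)^{-5}<\infty$.

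Now $a-d_xu$ is an entire $H^{-1}$-valued function of polynomial growth, so it is a polynomial. Applying $d_x$ gives $\xi=\sum(D_j-x_j)c_j(x)$, for polynomials $c_j$ with coefficients in the distributional completion of $N$. The substitution $x^\alpha n\mapsto D^\alpha n$ fixes the left side and annihilates the right. Hence $\xi=0$.
\end{proof}

\subsection{Admissible parameters}
From now on $X$ has Picard rank at most three, and $\beta=\beta(s)$ and $\kappa$ are given by \eqref{eq:beta}. The next argument is a version of the simplex lemma for rational points on quadrics \cite{KdS}.

\begin{lemma}\label{lem:dioph}
Every open interval contains uncountably many admissible $s$.
\end{lemma}

\begin{proof}
The condition on $Z$ excludes only countably many $s$. So it suffices to find uncountably many $s$ for which $\beta(s)$ is badly approximable.

Fix a norm on $H^2(X,\R)$. Say that $x\in H^2(X,\mathbb Q)$ is a \emph{point of height $r$} if $x=c/r$, where $r$ is a positive integer, $c$ is integral and $c^2\in2r\ZZ$. If $x,x'$ have heights $r,r'$, then expanding the square shows that $rr'(x-x')^2\in\ZZ$. We also have
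\begin{equation}\label{eq:spacelike}
(\beta(s)-\beta(s'))^2=2\omega^2(\cosh(s-s')-1)\geq\omega^2(s-s')^2.
\end{equation}
We first find $\epsilon>0$ and a Cantor set of $s$ satisfying
\begin{equation}\label{eq:spinBA}
|\beta(s)-x|\geq\epsilon/r\qquad\text{for all }r\text{ and all points }x\text{ of height }r.
\end{equation}

Start from a closed subinterval of small length $\delta$. At stage $k\geq0$ we have an interval $I$ of length $10^{-k}\delta$. Suppose that $s,s'\in I$ violate \eqref{eq:spinBA} for points $x,x'$ with heights $r,r'\in[10^k,10^{k+1})$. Then $|x-x'|\leq C(\delta+\epsilon)10^{-k}$. For $\delta$ and $\epsilon$ small, the integer $rr'(x-x')^2$ must therefore vanish. Now \eqref{eq:spacelike} gives $(s-s')^2\leq C\epsilon(\delta+\epsilon)10^{-2k}$. Taking $\epsilon$ small compared with $\delta$, independently of $k$, we obtain $|s-s'|<10^{-k-1}\delta$.

Divide $I$ into ten equal closed parts. At most two of them contain a violation at these heights, and we keep two disjoint parts among the others. Iterating produces the Cantor set.

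It remains to show that \eqref{eq:spinBA} implies that $\beta$ is badly approximable. Give $W=\Gamma\oplus\Gamma^*$ the quadratic form $(\gamma,m)\mapsto m(\gamma)$. Then $S=\Lambda^{\mathrm{even}}\Gamma^*=H^{\mathrm{even}}(X,\ZZ)$ is a lattice in a half-spin representation. For $Q\geq1$, consider the element $g_Q$ of the real spin group which acts on $S$ by
$$(r,c,d)\mapsto\big(Q^{-2}r,\ c-r\beta,\ Q^2(d-c\beta+r\beta^2/2)\big).$$
It acts on $W$ by $(\gamma,m)\mapsto(Q^{-1}\gamma,\ Q(m+\beta(\gamma,\cdot)))$.

The nonzero vectors of $g_QS$ are bounded away from zero, uniformly in $Q$. Indeed, the invariant integer $c^2-2rd$ vanishes on a short vector. Then \eqref{eq:spinBA} forces $r=0$, and integrality forces $c=0$ and $d=0$. The lattices $g_QS$ have fixed covolume, so by Mahler's criterion they form a relatively compact set. Hence the nonzero vectors of $g_Q\Lambda^2S$ are also bounded away from zero.

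The rational representations $\Lambda^2S_{\mathbb Q}$ and $\Lambda^2W_{\mathbb Q}$ are both the adjoint representation, so the same holds for $g_Q\Lambda^2W$. By Minkowski's second theorem, the first two successive minima of $g_QW$ satisfy $\lambda_1\lambda_2\leq C\lambda_1^{6/7}$. Thus $\lambda_1>\lambda$ for some small $\lambda>0$ independent of $Q$. Taking $Q=|\gamma|/\lambda$, and using the maximum of the norms of the two components, gives $|\gamma|\,|m+\beta(\gamma,\cdot)|\geq\lambda^2$.
\end{proof}

\subsection{The correspondence}
Fix an admissible $s$, and write $\ch^B=e^{-B}\ch$. From \eqref{eq:beta} we have $(\beta+B)^2=-\omega^2$ and $\kappa\cdot(\beta+B)=0$, while $\eta\cdot\ch_1^B(E)=0$ for every $E$. So \eqref{eq:RR} becomes
\begin{equation}\label{eq:charges}
\begin{split}
\rk\Phi(E)&=-\Rea Z(E)+\sinh s\,\Ima Z(E)=\frac{\Ima(e^{-i\pi\phi_0}Z(E))}{\sin\pi\phi_0},\\
\deg\Phi(E)&=-\frac{\cosh s}{\pi}\,\Ima Z(E)=-\frac{\Ima Z(E)}{\pi\sin\pi\phi_0}.
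\end{split}
\end{equation}
These formulae are equivalent to Theorem \ref{thmB} (ii).

By admissibility, a class of rank zero has $Z=0$, and so has degree zero. Every holomorphic bundle lies in the image of $\Phi$, so the hypothesis of Proposition \ref{prop:abelian} holds. Holomorphic bundles are therefore closed under kernels, cokernels and extensions of $\D$-modules. It follows that $\T$ consists of the bounded complexes whose cohomology modules are holomorphic bundles. Hence
$$\mathcal A=\{E\in D^b(X):\Phi(E)\text{ is a holomorphic bundle}\}$$
is the heart of a bounded t-structure, and its subobjects correspond exactly to subbundles. We must identify $\mathcal A$ with a heart of $\sigma$.

\begin{lemma}\label{lem:HN}
Holomorphic bundles have Harder--Narasimhan filtrations with respect to the slope, and semistable bundles have finite Jordan--H\"older filtrations.
\end{lemma}

\begin{proof}
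Fix $\E$. We claim that the subbundles $\Pi\E=\Phi(E')$ of slope at least $\mu(\E)$ give only finitely many values of $\ch(E')=(r,c,d)$. Their ranks are bounded and their degrees are bounded below, so $\|\nb\Pi\|_2$ is bounded by Lemma \ref{lem:cw}.

Applying the same lemma for any other flat K\"ahler form $\kappa'$ bounds the degree with respect to $\kappa'$. These forms span $H^{1,1}(X,\R)$, so $c+r\beta$ is bounded by \eqref{eq:RR}. Pairing with $\eta$ bounds $r$, since $\eta\cdot c=0$ and $\eta\cdot\beta\neq0$. This in turn bounds $c$, and the bound on the rank then bounds $d$. The claim follows.

We may therefore choose a subbundle of maximal slope, and of maximal rank among those, and then repeat in the quotient. Every subbundle of $\E$ obtained in this way has slope at least $\mu(\E)$. Their ranks strictly increase, so the process ends. The claim similarly bounds the length of a chain of subbundles of slope $\mu(\E)$.
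\end{proof}

By \eqref{eq:charges}, each nonzero $E\in\mathcal A$ has $Z(E)\in\R_{>0}e^{i\pi\phi}$ for a unique $\phi\in(\phi_0,\phi_0+1)$. Its slope is
$$\mu(\Phi(E))=-\frac{\sin\pi\phi}{\pi\sin\pi(\phi-\phi_0)},$$
which increases strictly with $\phi$. By Lemma \ref{lem:HN} and \cite[Proposition 5.3]{Br2}, the slope semistable bundles and their shifts define a slicing $\cQ$ of $D^b(X)$ which is compatible with $Z$. Each $\cQ(\phi)$ has finite length, and $\mathcal A=\cQ((\phi_0,\phi_0+1])$.

We recall the definition of $\sigma$ \cite{Br3,MS}. Let $\mathsf T$ consist of the coherent sheaves whose torsion-free part has all its Harder--Narasimhan $\omega$-slopes greater than $B\cdot\omega$. Let $\mathsf F$ consist of the torsion-free sheaves with all these slopes at most $B\cdot\omega$. Then $\cP((0,1])$ is the tilt $\langle\mathsf F[1],\mathsf T\rangle$.

\begin{proposition}\label{prop:same}
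We have $\cQ=\cP$.
\end{proposition}

\begin{proof}
We follow the argument of \cite[Section 10]{Br3}. The bundle $\Phi(\cO_x)$ has $K=0$ and only scalar endomorphisms, so it is stable by Theorem \ref{thmA}. Thus every $\cO_x$ is stable in $\cQ(1)$.

Let $E$ be $\cQ$-stable with phase in $(0,1]$, and suppose it is not a skyscraper sheaf. Comparing phases gives $\Ext^i(E,\cO_x)=0$ for $i<0$, and $\Ext^i(\cO_x,E)=0$ for $i\leq0$. By Serre duality, $\Ext^i(E,\cO_x)=0$ for all $x$ unless $i$ is $0$ or $1$. So $E$ is a complex of vector bundles in degrees $-1$ and $0$.

Taking extensions, every object of $\cQ((0,1])$ has cohomology sheaves only in degrees $-1$ and $0$, and the first of these is torsion-free. Hence $\cQ((0,1])=\langle\mathsf F'[1],\mathsf T'\rangle$ for a torsion pair $(\mathsf T',\mathsf F')$ of sheaves, where $\mathsf F'$ consists of torsion-free sheaves. In particular, torsion sheaves lie in $\mathsf T'$.

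Let $G$ be a slope stable sheaf. Its $\mathsf T'$-part has $\Ima Z\geq0$, and its $\mathsf F'$-quotient has $\Ima Z\leq0$. If both were nonzero, the slope of the subsheaf would be at least $B\cdot\omega$ and that of the quotient at most $B\cdot\omega$, contradicting stability. So exactly one of $G$ and $G[1]$ lies in $\cQ((0,1])$. The same is true of $\cP((0,1])$, and in both cases the choice is determined by $Z(G)$.

It follows that $\mathsf T\subset\mathsf T'$ and $\mathsf F\subset\mathsf F'$, so the two torsion pairs agree. The slicings have the same heart and the same central charge, and hence are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Density is Lemma \ref{lem:dioph}, and (ii) follows from \eqref{eq:charges}. Proposition \ref{prop:same} gives $\mathcal A=\cP((\phi_0,\phi_0+1])$, which together with Proposition \ref{prop:FM} proves (i). It also shows that $E\in\mathcal A$ is $\sigma$-polystable if and only if $\Phi(E)$ is a polystable bundle. Every polystable object has a shift in $\mathcal A$, so (iii) follows from Theorem \ref{thmA}.
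\end{proof}

\begin{example}
Let $M$ be a line bundle with $c_1(M)+\beta>0$, and let $I_x$ be the ideal sheaf of a point. Suppose that $I_x\otimes M$ lies in $\mathcal A$. Its transform is then the space of rapidly decreasing functions in Fock space which vanish on $x+\Gamma$. Although $I_x\otimes M$ is not locally free, this space is a holomorphic bundle over $A_\theta$. The sheaf is $\sigma$-stable exactly when this bundle has a Hermitian metric for which the multiplication operators satisfy
$$[z_1^*,z_1]+[z_2^*,z_2]=\frac{\sin\pi\phi}{\pi\sin\pi(\phi-\phi_0)},$$
where $\pi\phi$ is the argument of $Z(I_x\otimes M)$.
\end{example}

\begin{thebibliography}{HKKP}

\bibitem[ANS]{ANS} A. Astashkevich, N. Nekrasov and A. Schwarz, \emph{On noncommutative Nahm transform}, Comm. Math. Phys. 211 (2000).

\bibitem[AB]{AB} M. F. Atiyah and R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A 308 (1983).

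\bibitem[BK]{BK} G. Bhattacharya and M. Kontsevich, \emph{A generalization of King's equation via noncommutative geometry}, arXiv preprint (2020).

\bibitem[Bl]{Bl} J. Block, \emph{Duality and equivalence of module categories in noncommutative geometry II: Mukai duality for holomorphic noncommutative tori}, arXiv preprint (2006).

\bibitem[BV]{BV} A. Bondal and M. Van den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. 3 (2003).

\bibitem[Br1]{Br1} T. Bridgeland, \emph{Equivalences of triangulated categories and Fourier--Mukai transforms}, Bull. London Math. Soc. 31 (1999).

\bibitem[Br2]{Br2} T. Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).

\bibitem[Br3]{Br3} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).

\bibitem[CY]{CY} T. C. Collins and S.-T. Yau, \emph{Moment maps, nonlinear PDE, and stability in mirror symmetry}, arXiv:1811.04824.

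\bibitem[CZ]{CZ} T. C. Collins and Y. Zhang, \emph{The deformed Vortex equations and equivariant stability conditions}, arXiv:2607.17459.

\bibitem[Co]{Co} A. Connes, \emph{$C^*$-alg\`ebres et g\'eom\'etrie diff\'erentielle}, C. R. Acad. Sci. Paris 290 (1980).

\bibitem[CR]{CR} A. Connes and M. A. Rieffel, \emph{Yang--Mills for non-commutative two-tori}, Contemp. Math. 62 (1987).

\bibitem[DH]{DH} R. Dervan and M. Hallam, \emph{The universal structure of moment maps in complex geometry}, arXiv preprint (2023).

\bibitem[DMS]{DMS} R. Dervan, J. B. McCarthy and L. M. Sektnan, \emph{$Z$-critical connections and Bridgeland stability conditions}, arXiv:2012.10426.

\bibitem[Do]{Do} S. K. Donaldson, \emph{Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. 50 (1985).

\bibitem[HKKP]{HKKP} F. Haiden, L. Katzarkov, M. Kontsevich and P. Pandit, \emph{Towards categorical K\"ahler geometry}, arXiv:2609.00978.

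\bibitem[HO]{HO} M. B. Hastings and R. O'Donnell, \emph{Optimizing strongly interacting fermionic Hamiltonians}, Proceedings of STOC (2022).

\bibitem[H\"o]{Ho} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, third edition, North-Holland (1990).

\bibitem[HMS]{HMS} D. Huybrechts, E. Macr\`i and P. Stellari, \emph{Stability conditions for generic K3 categories}, Compos. Math. 144 (2008).

\bibitem[KS]{KS} J. Keller and C. Scarpa, \emph{$Z$-critical equations for holomorphic vector bundles on K\"ahler surfaces}, arXiv:2405.03312.

\bibitem[KdS]{KdS} D. Kleinbock and N. de Saxc\'e, \emph{Rational approximation on quadrics: a simplex lemma and its consequences}, Enseign. Math. 64 (2018).

\bibitem[LS]{LS} Y. Li and H.-Y. Sun, \emph{A three-block higher-rank deformed Hermitian--Yang--Mills correspondence on $\mathbb P^1\times\mathbb P^1$}, arXiv:2610.18788.

\bibitem[MS]{MS} E. Macr\`i and B. Schmidt, \emph{Lectures on Bridgeland stability}, arXiv:1607.01262.

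\bibitem[MYY]{MYY} H. Minamide, S. Yanagida and K. Yoshioka, \emph{Some moduli spaces of Bridgeland's stability conditions}, Int. Math. Res. Not. (2014).

\bibitem[NS]{NS} N. Nekrasov and A. Schwarz, \emph{Instantons on noncommutative $\R^4$, and $(2,0)$ superconformal six dimensional theory}, Comm. Math. Phys. 198 (1998).

\bibitem[Or]{Or} D. Orlov, \emph{Remarks on generators and dimensions of triangulated categories}, Mosc. Math. J. 9 (2009).

\bibitem[Po]{Po} A. Polishchuk, \emph{Classification of holomorphic vector bundles on noncommutative two-tori}, Doc. Math. 9 (2004).

\bibitem[PS]{PS} A. Polishchuk and A. Schwarz, \emph{Categories of holomorphic vector bundles on noncommutative two-tori}, Comm. Math. Phys. 236 (2003).

\bibitem[Pre]{Pre} \emph{A Donaldson--Uhlenbeck--Yau correspondence for objects of the derived category}, arXiv:2612.39564.

\bibitem[Ri]{Ri} M. A. Rieffel, \emph{Projective modules over higher-dimensional non-commutative tori}, Canad. J. Math. 40 (1988).

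\bibitem[SW]{SW} N. Seiberg and E. Witten, \emph{String theory and noncommutative geometry}, J. High Energy Phys. 09 (1999).

\bibitem[UY]{UY} K. Uhlenbeck and S.-T. Yau, \emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl. Math. 39 (1986).

\bibitem[We]{We} H. C. Wente, \emph{An existence theorem for surfaces of constant mean curvature}, J. Math. Anal. Appl. 26 (1969).

\end{thebibliography}
\end{document}
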